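\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\kk}{\mathbf k}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\xx}{\mathbf x}
\newcommand{\0}{\mathbf 0}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\bg}{\mathrm{bg}}
\newcommand{\BB}{\mathrm B}
\newcommand{\LL}{\mathrm L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dpp}{\frac{\dd\pp}{(2\pi)^3}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Damping of phonons in Bose gas from first principles}
\author{Claude}
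\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gibbs state of a three-dimensional Bose gas with pair potential $\kappa v$, at a fixed chemical potential and an arbitrary fixed temperature. We prove that the spectral measure of density fluctuations has an expansion to first order in $\kappa$, uniformly in the volume. The imaginary part of the resulting correction to the phonon energy is given by the Beliaev and Landau rates, which Derezi\'nski and Pettinari obtained by formal perturbation theory. We assume no condensation and make no $c$-number substitution. We also find the real part of the correction, and the low momentum asymptotics of the damping at every positive temperature.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study bosons in the periodic box $\Lambda=]-L/2,L/2]^3$ with a pair potential $\kappa v$. Throughout the paper
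\begin{equation}\label{ass}
v\in C_c^\infty(\R^3)\text{ is real and rotation invariant},\qquad \hat v>0 .
\end{equation}
An example is $v=(u*u)\e^{-|\xx|^2}$, with $u\ne0$ real, radial and in $C_c^\infty$. The chemical potential $\nu>0$ and the inverse temperature $\beta\in]0,\infty]$ are arbitrary and fixed, and $\kappa>0$ is small. With momenta in $\Xi_L=\frac{2\pi}L\mathbb Z^3$, the Hamiltonian is
\begin{equation}\label{H}
H=\sum_\pp\frac{|\pp|^2}2a_\pp^*a_\pp+\frac\kappa{2L^3}\sum_{\pp,\qq,\kk}\hat v(\kk)a^*_{\pp+\kk}a^*_{\qq-\kk}a_\pp a_\qq-\nu N .
\end{equation}
Its Gibbs state is denoted by $\av\cdot$. For $\beta=\infty$ this means the uniform mixture of the ground states.

In Bogoliubov's theory \cite{Bo} the excitations of this gas are free \emph{phonons} of energy $\omega(\kk)$. Here, with $w:=\nu v/\hat v(\0)$, we write
\[
\omega(\kk):=\sqrt{\tfrac14|\kk|^4+\hat w(\kk)|\kk|^2},\qquad y_\kk:=\frac{2\omega(\kk)}{|\kk|^2},\qquad\rho(\kk):=\frac1{\e^{\beta\omega(\kk)}-1}.
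\]
The terms neglected in that theory are expected to give the phonon energy the imaginary part $-\kappa(\gamma_\BB+\gamma_\LL)$. With $\qq:=\kk-\pp$, the \emph{Beliaev} and \emph{Landau rates} \cite{Be,HM} are
\begin{align}
\gamma_\BB&:=\frac\pi2\int\dpp\,j(\kk;\pp,\qq)^2\big(1+\rho(\pp)+\rho(\qq)\big)\,\delta\big(\omega(\pp)+\omega(\qq)-\omega(\kk)\big),\label{gB}\\
\gamma_\LL&:=\pi\int\dpp\,j(\pp;\kk,\qq)^2\big(\rho(\qq)-\rho(\pp)\big)\,\delta\big(\omega(\pp)-\omega(\qq)-\omega(\kk)\big),\label{gL}
\end{align}
where
\begin{equation}\label{j}
j(\kk;\pp,\qq):=\sqrt{\frac{\hat v(\0)}\nu}\,\frac{\hat w(\kk)(1-y_\pp y_\qq)+\hat w(\pp)(1+y_\kk y_\qq)+\hat w(\qq)(1+y_\kk y_\pp)}{2\sqrt{y_\kk y_\pp y_\qq}} .
\end{equation}
These are the integrals of Derezi\'nski and Pettinari \cite{DP1}, whose Bogoliubov coefficients satisfy $(c_\kk+s_\kk)^2=y_\kk$. They assume condensation, replace the zero mode by a number, and apply second order perturbation theory to the Liouvillean. They then prove asymptotic formulas for the integrals at low momenta and temperatures. The link with \eqref{H} remains formal, since neither the substitution nor the remainder of the perturbation series is estimated.

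Our main result is that \eqref{gB} and \eqref{gL} give the exact first order damping for the Hamiltonian \eqref{H}, with the thermodynamic limit taken \emph{before} $\kappa\to0$.

We observe phonons through the density modes $N_\kk:=\sum_\pp a^*_{\pp+\kk}a_\pp$, as scattering experiments do. Let $\Psi_a$ be an orthonormal eigenbasis of $H$ and $N$, with energies $E_a$ and Gibbs weights $P_a$. For $\kk\in\Xi_L\setminus\{\0\}$ put
\begin{align}
\mu&:=\frac2{|\kk|^2\av N}\sum_{E_b>E_a}(P_a-P_b)(E_b-E_a)\,|(\Psi_b|N_\kk\Psi_a)|^2\,\delta_{E_b-E_a},\label{mu}\\
\tilde\omega&:=\sqrt{\tfrac14|\kk|^4+\kappa\av NL^{-3}\hat v(\kk)|\kk|^2}.\notag
\end{align}
Up to normalization, $\mu$ is the dynamic structure factor times $E(1-\e^{-\beta E})$. It is a probability measure by the $f$-sum rule. The number $\tilde\omega$ is the Bogoliubov energy at the true density. The \emph{self-energy} $\Sigma$ and the \emph{survival amplitude} $A$ are defined by
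\[
\int\frac{\mu(\dd E)}{z-E}=\frac1{z-\tilde\omega-\Sigma(z)},\qquad A(t):=\int\e^{-\ii t(E-\tilde\omega)}\mu(\dd E).
\]
An unadorned limit is always taken along an arbitrary sequence with
\begin{equation}\label{lim}
\kappa\to0,\qquad L\ge|\log\kappa|,\qquad\Xi_L\ni\kk_L\to\kk\ne\0,
\end{equation}
finite volume quantities being evaluated at $\kk_L$. There is no upper bound on $L$, so this covers all limit points as $L\to\infty$ at fixed $\kappa$, followed by $\kappa\to0$.

To describe the limit we need some auxiliary functions. For $\sigma,\sigma'=\pm$ and $\qq=\kk-\pp$ let
\begin{align*}
E_{\sigma\sigma'}&:=\sigma\omega(\pp)+\sigma'\omega(\qq),\qquad
\vartheta_{\sigma\sigma'}:=\sigma\big(\rho(\qq)+\tfrac12\big)+\sigma'\big(\rho(\pp)+\tfrac12\big),\\
r_{\sigma\sigma'}&:=\frac{\frac12(\kk\cdot\pp)(\kk\cdot\qq)(\sigma\sigma'y_\pp y_\qq-1)+\hat w(\pp)\,\kk\cdot\pp+\hat w(\qq)\,\kk\cdot\qq}{\sqrt{y_\pp y_\qq}},\\
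S(\pp)&:=\frac{1+2\rho(\pp)}{y_\pp},\qquad n(\pp):=\frac{(1+y_\pp^2)S(\pp)}4-\frac12 .
\end{align*}
Define a positive measure $\tau_\kk$ and numbers $I_\kk$, $m_\kk$ by
\begin{align}
\int\varphi\,\dd\tau_\kk&:=\frac{\hat v(\0)}{\nu|\kk|^2}\sum_{\sigma,\sigma'}\int_{E_{\sigma\sigma'}>0}\dpp\,\frac{E_{\sigma\sigma'}\vartheta_{\sigma\sigma'}r_{\sigma\sigma'}^2}{(E_{\sigma\sigma'}+\omega(\kk))^2}\,\varphi(E_{\sigma\sigma'}),\label{tau}\\
I_\kk&:=\frac{\hat v(\0)}\nu\int\dpp\,(\kk\cdot\pp)^2\Big(3n(\pp)+\frac{\hat w(\pp)}{|\kk|^2}\big(S(\qq)-S(\pp)\big)\Big),\notag\\
m_\kk&:=\frac{I_\kk-\tau_\kk(\R)}{2\omega(\kk)}.\notag
\end{align}

The first theorem gives the whole spectral measure to first order in $\kappa$.

\begin{thm}\label{T1}
The measure $\tau_\kk$ is finite, and for every bounded continuous $\varphi$
\[
\lim\frac1\kappa\int\varphi(E)(E-\tilde\omega)^2\mu(\dd E)=\int\varphi\,\dd\tau_\kk,\qquad
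\lim\frac1\kappa\int(E-\tilde\omega)\mu(\dd E)=m_\kk .
\]
\end{thm}

The second is the Fermi Golden Rule for \eqref{H}.

\begin{thm}\label{T2}
There is a finite set $\mathcal E\subset]0,\infty[$, empty if $\omega$ has no stationary points, such that for $|\kk|\notin\mathcal E$ the limits
\[
\delta(\kk):=\lim_{\varepsilon\searrow0}\lim\frac{\Sigma(\tilde\omega+\ii\varepsilon)}\kappa=\lim_{t\to+\infty}\lim\frac{\ii(A(t)-1)}{\kappa t}
\]
exist and coincide. They satisfy
\[
\operatorname{Im}\delta(\kk)=-\gamma_\BB-\gamma_\LL,\qquad\operatorname{Re}\delta(\kk)=m_\kk-\mathrm{PV}\!\int\frac{\tau_\kk(\dd E)}{E-\omega(\kk)} .
\]
In particular,
\[
\lim_{t\to+\infty}\lim\frac{1-|A(t)|^2}{2\kappa t}=\gamma_\BB+\gamma_\LL .
\]
\end{thm}

Radial functions will also be regarded as functions of the radius. If $\hat w''(0)>-\frac12$, our potentials satisfy the hypotheses of \cite[Theorems 1.1 and 1.2]{DP1}. The asymptotics proved there, including Beliaev's law $3\hat v(\0)|\kk|^5/(640\pi\nu)$, thus become statements about the Hamiltonian \eqref{H}. The next theorem extends the Landau asymptotics to all temperatures and drops the condition on $\hat w''(0)$.

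\begin{thm}\label{T3}
For every $\beta<\infty$,
\begin{multline*}
\lim_{\kk\to\0}\frac{-\operatorname{Im}\delta(\kk)}{|\kk|}\\
=\frac{\hat v(\0)\beta}{32\pi\nu}\int_{\{q>0\,:\,|\omega'(q)|>\sqrt\nu\}}\Big(\frac{\nu q}{\omega'(q)}+\frac{q^2\hat w(q)}{2\omega(q)}\Big)^2\frac{q^2\,\dd q}{|\omega'(q)|\sinh^2\frac{\beta\omega(q)}2}.
\end{multline*}
\end{thm}

If $\hat w''(0)>-\frac12$, the right side behaves as $3\pi^3\hat v(\0)/(40\beta^4\nu^3)$ for $\beta\to\infty$, in agreement with \cite{HM,DP1}. If $\hat w''(0)<-\frac12$, the domain of integration stays away from $0$ and the right side is exponentially small in $\beta$. For contact interactions the corresponding integral is known in physics \cite{PS}.

Our results have two limitations. First, they concern the first order in $\kappa$ at fixed $t$, hence also times that diverge sufficiently slowly. One expects $A(t)\approx\e^{-\ii\kappa t\delta(\kk)}$ up to $t\sim1/\kappa$, and we do not prove this. Second, \eqref{ass} is more restrictive than what is needed in \cite{DP1} for the study of the integrals.

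The proof uses no perturbation series. We work with the scalar product $\av{[F^*,[H,G]]}$, for which the Liouvillean is self-adjoint. Commutators of distant observables vanish, so this scalar product involves only \emph{local and static} expectations, and these can be determined from the free energy. The equation of motion of the density supplies an explicit factor $\sqrt\kappa$. For this reason the Bogoliubov approximation of the static state is enough to find the spectrum one order beyond Bogoliubov theory.

We end with remarks on earlier work. The formal weak coupling computation at zero temperature is in \cite{DLN} for the imaginary part and in \cite{DP2} for the real part. Formal expansions of the density response are much older, see e.g.\ \cite{SK}. Bogoliubov's excitation spectrum was proved in the mean-field limit in \cite{S}, with corrections in \cite{BPS}. It was extended in \cite{DN} to our scaling, for volumes bounded by a power of the density. In the thermodynamic limit, static results include the ground state energy at high density \cite{GS}, the free energy of the dilute gas \cite{HHNST}, and recent preprints on condensation and depletion in the dilute gas \cite{O}. We do not use them. For the dynamics, Chen and Hott \cite{CH} derive Boltzmann collision terms near a condensate, in boxes whose size is fixed or tied to the density. With our order of limits, \cite{F} establishes the Hartree approximation. Decay of equilibrium correlations for short kinetic times is known for certain lattice models in dimension at least four \cite{LS,MNST}. We know of no earlier proof of phonon damping rates for \eqref{H} in the thermodynamic limit.

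Section \ref{s2} treats the static properties of the Gibbs state. Section \ref{s3} studies the Liouvillean and proves Theorem \ref{T1}. Section \ref{s4} evaluates the rates and proves Theorems \ref{T2} and \ref{T3}.

\section{Equilibrium state of Bose gas}\label{s2}

\subsection{Fluctuation operators}

Put $\lambda:=\kappa\hat v(\0)/\nu$, so that $\kappa v=\lambda w$. The symbols $o$ and $O$ refer to \eqref{lim}. Constants $c,C>0$ may depend on $v,\nu,\beta$ and on fixed cubes and test functions, but not on $\kappa,L$. For $\beta=\infty$, terms with a factor $\beta^{-1}$ are omitted.

Let $h=-\frac12\Delta$, $\epsilon_\pp=\frac12|\pp|^2$ and $T=\dG(h)$. We identify functions with multiplication operators. For a one-particle operator $A$ set
\[
X(A):=\sqrt\lambda\,\dG(A)-\lambda^{-1/2}(1|A1),\qquad\phi_\pp:=X(\e^{\ii\pp\xx}),
\]
where $1$ is the constant function. Since $\hat w(\0)=\nu$, for large $L$
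\begin{equation}\label{TV}
H=T+V-\frac{\lambda w(\0)}2N-\frac{\nu L^3}{2\lambda},\qquad V:=\frac1{2L^3}\sum_\pp\hat w(\pp)\phi_\pp^*\phi_\pp .
\end{equation}
For fixed $\kappa,L$ the eigenvectors are smooth and the energy grows quadratically in $N$, so all expectations below are finite. The Gibbs state is invariant under translations, coordinate reflections and complex conjugation. Define
\[
\sK:=L^{-3}\sum_\pp\epsilon_\pp\av{a_\pp^*a_\pp}\delta_\pp,\qquad
\sS:=L^{-6}\sum_\pp\av{\phi_\pp^*\phi_\pp}\delta_\pp,\qquad\bar n:=\lambda\av NL^{-3}.
\]
Then
\begin{equation}\label{S}
\av{X(f)^*X(f)}=\int|\hat f|^2\dd\sS,\qquad(\bar n-1)^2\le\lambda\,\sS(\{\0\}).
\end{equation}

Let $D$ be a cube; we always take it to contain $\operatorname{supp}w$. Let $e=|D|^{-1/2}1_D$, and let $Q=Q_D$ be the projection onto functions supported in $D$ with mean zero. Put $N_D=\dG(1_D)$ and $N_D^>=\dG(Q)$, and let $T_D$ be the kinetic energy in $D$ with Neumann conditions. These three operators commute, and $N_D^>\le C|D|^{2/3}T_D$. Set
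\[
Y_D:=1+\lambda N_D,\qquad M_D:=1+N_D^>+X(1_D)^2,\qquad\text{so that }\lambda M_D\le CY_D^2 .
\]
For $A$ acting in $L^2(D)$,
\begin{equation}\label{dec}
\begin{split}
X(A)={}&(e|Ae)\big(X(1_D)-\sqrt\lambda N_D^>\big)+\sqrt\lambda\,\dG(QAQ)\\
&+\sqrt\lambda\big(a^*(QAe)a(e)+a^*(e)a(QA^*e)\big).
\end{split}
\end{equation}
Thus $X(A)$ commutes with $N_D$, changes $N_D^>$ by at most one, and
\begin{equation}\label{Xb}
\|X(A)\Psi\|\le C\|A\|\,\|(Y_DM_D)^{1/2}\Psi\| .
\end{equation}
If $(1|A1)=0$, one can replace $M_D$ by $1+N_D^>$ in \eqref{Xb}.

\subsection{Large densities}

The following estimate combines superstability \cite{R} with an energy--entropy balance inequality \cite{BR}. Removing one particle with a weight is in the spirit of \cite{Li}.

\begin{lemma}\label{tail}
For every cube $D$ there is $C_D$ such that $\av{Y_D^m1(Y_D>C_D)}=O(\lambda^m)$ for all $m\in\mathbb N$. In particular, $\bar n=O(1)$.
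\end{lemma}

\begin{proof}
Let $\eta=\e^{-\varepsilon|\xx|}$, with the distance on the torus and a small fixed $\varepsilon>0$. Put
\[
\mathcal N=\dG(\eta^2),\quad t=\lambda^{3/4},\quad G=\e^{t\mathcal N},\quad A_\pp=G\,a(L^{-3/2}\eta\,\e^{\ii\pp\xx}).
\]
The inequality $x\ge-\e^{-x}$ with $x=\beta(E_b-E_a+\epsilon_\pp)$ gives
\[
\av{A_\pp^*[H,A_\pp]+\epsilon_\pp A_\pp^*A_\pp}\ge-\beta^{-1}\e^{-\beta\epsilon_\pp}\av{A_\pp A_\pp^*}.
\]
For $\beta=\infty$ the left side is nonnegative. We sum over $\pp$. On the right,
\[
\sum_\pp\e^{-\beta\epsilon_\pp}A_\pp A_\pp^*=G\big(\dG(\eta\e^{-\beta h}\eta)+\Tr\eta\e^{-\beta h}\eta\big)G\le G^2(\mathcal N+C).
\]
For the left side put $F_j=\eta(\xx_j)\exp(t\sum_{i\ne j}\eta(\xx_i)^2)$ and $W_j=\lambda\sum_{i\ne j}w(\xx_i-\xx_j)$. Removing particle $j$ changes $H$ into $H-h_j-W_j+\nu$, and the terms with $\epsilon_\pp$ cancel $h_j$. Hence $\Psi_a$ contributes
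\[
\sum_j\big(F_j\Psi_a\big|(H-E_a-W_j+\nu)F_j\Psi_a\big)=\sum_j\big(\Psi_a\big|\big(\tfrac12|\nabla F_j|^2+(\nu-W_j)F_j^2\big)\Psi_a\big).
\]
Since $|\nabla F_j|^2\le CF_j^2(1+t^2\mathcal N)$ and $\sum_jF_j^2\le\mathcal NG^2$, we obtain
\begin{equation}\label{eeb}
\Big\langle\sum_jW_jF_j^2\Big\rangle\le C\av{G^2(1+\mathcal N+t^2\mathcal N^2)} .
\end{equation}

Partition $\Lambda$ into cubes $\Box$ of side between $1$ and $2$, and let $z_\Box=\sum_{\xx_i\in\Box}\eta(\xx_i)$. Take a Schwartz function $u\ge0$ with $u\ge1$ on $\{|\xx|\le4\}$ and $\hat u$ compactly supported. Then $\hat w\ge c|\hat u|^2$, whence
\[
\sum_{i,j}\eta(\xx_i)\eta(\xx_j)w(\xx_i-\xx_j)\ge c\sum_\Box z_\Box^2 .
\]
The same sum with $|w|$ is at most $C\sum z_\Box^2$, and both constants are independent of $\varepsilon$. Where $w(\xx_i-\xx_j)\ne0$ we have $F_j^2=G^2\eta(\xx_i)\eta(\xx_j)(1+O(\varepsilon+t))$. By the Schwarz inequality, $\mathcal N^2\le C_\varepsilon\sum z_\Box^2$. For small $\varepsilon$ and $\lambda$ we conclude that $\sum_jW_jF_j^2\ge G^2(c\lambda\mathcal N^2-C\mathcal N)$.

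As $t^2=o(\lambda)$, \eqref{eeb} becomes $\av{G^2(c\lambda\mathcal N^2-C\mathcal N-C)}\le0$. The polynomial here is at least $-C/\lambda$, and it is at least $1$ when $\lambda\mathcal N\ge K$, for a suitable constant $K$. Therefore
\[
\av{\exp(2\lambda^{-1/4}(\lambda\mathcal N-K))}\le C/\lambda .
\]
The lemma follows because $N_D\le C\mathcal N$.
\end{proof}

\subsection{Static correlations}

We now show that $n$ and $S$ are the limiting momentum distribution and structure factor. We localize to Neumann boxes, as in \cite{HHNST}, use the excitation map of \cite{LNSS}, and differentiate the free energy as in Griffiths' argument \cite{Gr}.

\begin{prop}\label{static}
\begin{enumerate}
\item $\int\theta\,\dd\sK\to\int\dpp\theta(\pp)\epsilon_\pp n(\pp)$ if $\theta$ is bounded, and continuous away from $\0$.
\item $\int g\,\dd\sS\to\int\dpp g(\pp)S(\pp)$ if $g$ is continuous and rapidly decreasing. In particular, $\sS(\{\0\})\to0$ and $\bar n=1+o(\sqrt\lambda)$.
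\item For all $D$ and $m$, $\av{T_D+Y_D^mM_D}=O(1)$ and $\lambda\av{Y_D^mM_D^2}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Upper bound.} Let $s$ be the entropy per volume. For functions $\theta>0$ and $g\ge0$ put $\Omega=\sqrt{\theta^2\epsilon^2+2\theta\epsilon g}$ and
\[
\mathcal F(\theta,g):=\int\dpp\Big(\frac{\Omega-\theta\epsilon}2+\frac1\beta\log(1-\e^{-\beta\Omega})\Big).
\]
Substitute $a_\xx=\lambda^{-1/2}+\xi_\xx$. Then $H+\nu L^3/2\lambda$ becomes the normally ordered quadratic Bogoliubov Hamiltonian, plus $\sqrt\lambda$ times a cubic term, plus $\lambda$ times a quartic term. As a trial state take the $\xi$-vacuum in the zero mode and the Bogoliubov Gibbs state in the other modes. Its normally ordered two-point functions are bounded in position space. By Wick's theorem the cubic term contributes $0$ and the quartic one $O(\lambda L^3)$. The Gibbs variational principle and \eqref{TV} give
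\begin{equation}\label{up}
\int\dd\sK+\frac12\int\hat w\,\dd\sS-\frac s\beta\le\mathcal F(1,\hat w)+\frac{w(\0)}2(\bar n-1)+o(1).
\end{equation}

\emph{Step 2. A priori bounds.} Divide $\Lambda$ into translates of a cube $B$ of side $\ell\in[|\log\kappa|,2|\log\kappa|]$. Let $\varrho$ be the Gibbs state restricted to $B$. Subadditivity of the entropy gives $\ell^3s\le\Ent\varrho$.

Identify the Fock space over $L^2(B)$ with the subspace $\{N_B^>\le N_B\}$ of $l^2(\mathbb N_0)\otimes\Gamma_{\rm s}(\operatorname{Ran}Q_B)$, where the first factor records $N_B$. A superscript $>$ on a state denotes its restriction to the second factor. The restriction of $\varrho$ to the first factor has entropy at most $1+\log(1+\av{N_B})=O(\ell)$. Moreover, every state $\varrho'$ on the second factor satisfies
\begin{equation}\label{ideal}
\tfrac14\Tr T_B\varrho'-\beta^{-1}\Ent\varrho'\ge-C\ell^3,
\end{equation}
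by the variational principle for the ideal gas. Since $\av{T_B}=\ell^3\int\dd\sK$, we get $s/\beta\le\frac14\int\dd\sK+C$. Now \eqref{up} and \eqref{S} show that $\int\dd\sK+\int\hat w\,\dd\sS\le C$ and $\bar n\to1$.

It follows that $\av{T_D}$, $\av{N_D^>}$ and $\av{X(w)^2}$ are bounded. The function $f=w-\nu|D|^{-1}1_D$ has mean zero, so $\av{X(f)^2}$ is bounded by \eqref{Xb} and Lemma \ref{tail}. Hence $\av{X(1_D)^2}$ is bounded, and Lemma \ref{tail} gives the first half of (3). By \eqref{Xb},
\begin{equation}\label{loc}
\av{X(f)^*X(f)}\le C\|f\|_\infty^2\quad\text{if $f$ is supported in a unit cube.}
\end{equation}
Applying this to $\e^{\ii\qq\xx}f_0$, with a fixed $f_0$, we see that $\sS$ has uniformly bounded mass on unit balls.

\emph{Step 3. The Neumann basis.} Let $e_\pp$, $\pp\in\frac\pi\ell\mathbb N_0^3$, be the normalized cosine basis of $L^2(B)$. For $\pp\ne\0$ let $\alpha_\pp$ annihilate $e_\pp$ in the second factor. Let $\theta\ge\frac12$ be bounded and uniformly continuous and let $0\le g\in C_c$, both even in each coordinate. We claim that
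\begin{equation}\label{neu}
\begin{split}
\ell^{-3}\sum_{\pp\neq\0}\theta(\pp)\epsilon_\pp\av{\alpha_\pp^*\alpha_\pp}&=\int\theta\,\dd\sK+o(1),\\
\ell^{-3}\sum_\pp g(\pp)\av{X(e_\pp)^2}&=\int g\,\dd\sS+o(1).
\end{split}
\end{equation}
The second sum equals $\int g_\ell\,\dd\sS$, with $g_\ell(\qq)=\ell^{-3}\sum_\pp g(\pp)|\hat e_\pp(\qq)|^2$. The weight $\ell^{-3}|\hat e_\pp(\qq)|^2$ is a product of three probability distributions in the variables $p_i$, each bounded by $C\ell^{-2}(p_i-|q_i|)^{-2}$. Hence $g_\ell\to g$ uniformly and $|g_\ell(\qq)|\le C\prod_i(1+q_i^2)^{-1}$, which suffices by Step 2.

In the first sum the weight, relative to $\sK(\dd\qq)$, is $\ell^{-3}\epsilon_\pp|\hat e_\pp(\qq)|^2/\epsilon_\qq$. Integration by parts turns it into a convex combination, with coefficients $q_i^2/|\qq|^2$, of the weights obtained by replacing the $i$-th cosine by a sine. These obey the same bounds, and $\sK$ has bounded mass. This proves \eqref{neu}.

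\emph{Step 4. Lower bound.} Let $\chi_0$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Put
\[
\chi=\chi_0(\lambda^{1/8}N_B^>)\,1\big(|\lambda\ell^{-3}N_B-1|\le\lambda^{1/4}\big),\qquad\bar\chi=\sqrt{1-\chi^2}.
\]
We have $\av{N_B^>}\le C\ell^5$, and $\av{X(1_B)^2}\le C\ell^6$ by \eqref{loc}. Thus $\eta:=\av{\bar\chi^2}\to0$.

Write $\chi\varrho\chi=(1-\eta)\varrho_1$ and $\bar\chi\varrho\bar\chi=\eta\varrho_2$. Their sum is the average of the conjugates of $\varrho$ by the unitaries $\chi\pm\ii\bar\chi$. So it has at least the entropy of $\varrho$, and the same distribution of $N_B$. The entropy of a mixture of two states exceeds the mean of their entropies by at most $\log2$. Therefore
\begin{equation}\label{ent}
\ell^3s\le(1-\eta)\Ent\varrho_1^>+\eta\Ent\varrho_2^>+O(\ell).
\end{equation}

For $\pp\ne\0$, formula \eqref{dec} reads
\[
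X(e_\pp)=\Big(\sqrt{\lambda\ell^{-3}(N_B-N_B^>)}\,\alpha_\pp+\text{h.c.}\Big)+\sqrt\lambda\,\dG(Q_Be_\pp Q_B).
\]
On the sectors that matter for $\chi X(e_\pp)$, the square root is $1+O(\lambda^{1/4})$, $\alpha_\pp$ has norm $O(\lambda^{-1/16})$, and the last term is $O(\lambda^{3/8})$. Changing $N_B^>$ by one changes $\chi$ by $O(\lambda^{1/8})$. Hence $\|\chi X(e_\pp)-(\alpha_\pp+\alpha_\pp^*)\chi\|\le C\lambda^{1/16}$. Since $\av{X(e_\pp)^2}\le C\ell^3$ by \eqref{loc}, we get, uniformly in $\pp$,
\[
\av{X(e_\pp)^2}\ge\av{\chi(\alpha_\pp+\alpha_\pp^*)^2\chi}-o(1).
\]
The operators $\alpha_\pp^*\alpha_\pp$ commute with $\chi$. The oscillator Hamiltonian
\[
\sum_{\pp\ne\0}\big(\theta(\pp)\epsilon_\pp\alpha_\pp^*\alpha_\pp+\tfrac12g(\pp)(\alpha_\pp+\alpha_\pp^*)^2\big)
\]
has free energy $\ell^3(\mathcal F(\theta,g)+o(1))$. Apply its variational principle to $\varrho_1^>$, and apply \eqref{ideal} to $\varrho_2^>$. With \eqref{neu} and \eqref{ent} this yields
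\begin{equation}\label{low}
\int\theta\,\dd\sK+\frac12\int g\,\dd\sS-\frac s\beta\ge\mathcal F(\theta,g)+\frac{\av{\bar\chi T_B\bar\chi}}{4\ell^3}-o(1).
\end{equation}

\emph{Step 5. Proof of (1) and (2).} Let $\theta_1$ be bounded and uniformly continuous and let $g_1\in C_c$, both real and even in each coordinate. Take $\theta=1+t\theta_1$ and $g=\zeta\hat w+tg_1$. Here $0\le\zeta\le1$ is a radial cutoff equal to $1$ on $\operatorname{supp}g_1$. As $\hat w>0$, this choice is allowed for small $t$ of either sign. Subtract \eqref{up} from \eqref{low}, use $\zeta\hat w\le\hat w$, and let $\zeta\uparrow1$:
\begin{multline*}
\liminf\Big(t\int\theta_1\dd\sK+\frac t2\int g_1\dd\sS-\frac{\av{\bar\chi T_B\bar\chi}}{4\ell^3}\Big)\\
\ge\mathcal F(1+t\theta_1,\hat w+tg_1)-\mathcal F(1,\hat w).
\end{multline*}
For $t=0$ we find
\begin{equation}\label{bad}
\av{\bar\chi T_B\bar\chi}=o(\ell^3).
\end{equation}
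The derivative of the right side at $t=0$ is $\int\dpp(\theta_1\epsilon n+\frac12g_1S)$. Dividing by $t$ and letting $t\to0^\pm$ proves (1) and (2) for $\theta_1$ and $g_1$. Reflection invariance removes the parity condition. The general case of (1) follows because the limit has no atom at $\0$, and that of (2) from the bound on unit balls.

\emph{Step 6. End of the proof of (3).} The cube $B$ contains at least $c\ell^3$ disjoint translates $D_i$ of $D$. The operators $N^>_{D_i}$ commute with $N_B$ and $N_B^>$, and satisfy $N^>_{D_i}\le N_B^>$ and $\sum_iN_{D_i}^>\le CT_B$. Thus
\[
\sum_iN_{D_i}^>1(N_{D_i}^>>2\lambda^{-1/8})\le C\bar\chi T_B\bar\chi .
\]
By \eqref{bad} and translation invariance, $\av{N_D^>1(N_D^>>2\lambda^{-1/8})}\to0$. Using $\lambda N_D^>\le Y_D$ and Lemma \ref{tail}, we obtain for every $D$
\begin{equation}\label{ui}
\lambda\av{Y_D^m(1+N_D^>)^2}\to0 .
\end{equation}

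It remains to treat $X(1_D)$. Let $f_R=R^{-3}f(\cdot/R)$, where $f\in C_c^\infty$ is real and $\int f=|D|$. Then $1_D-f_R$ has mean zero. By \eqref{Xb} and \eqref{ui} in a larger cube, $\lambda\av{X(1_D-f_R)^4}\to0$. As functions of the positions,
\[
\lambda X(1_D)^4\le16\lambda X(1_D-f_R)^4+4(\lambda N_D-|D|)^2X(f_R)^2 .
\]
Use this where $Y_D\le C_D$, and Lemma \ref{tail} elsewhere. By (2),
\[
\limsup\lambda\av{Y_D^mX(1_D)^4}\le C\int|\hat f_R|^2S\,\dd\pp\le CR^{-3},
\]
because $S$ is bounded. Let $R\to\infty$.
\end{proof}

\subsection{Local polynomials}

Let $\cO_{\rm s}$ be the space of operators with kernel in $C_c^\infty(\R^6)$. Put
\[
\cO_0=\cO_{\rm s}+C_c^\infty(\R^3),\qquad\cO_1=\cO_0+C_c^\infty(\R^3)^3\cdot\nabla .
\]
Call an operator $Z$ \emph{null} if $Z1=Z^*1=0$. Then $X(Z)=\sqrt\lambda\,\dG(Z)$.

A \emph{monomial} is $\lambda^{j/2}$, $j\in\mathbb N_0$, times a product of factors $X(A)$, of degree $1$, and $\dG(Z)$ with $Z$ null, of degree $2$. Its \emph{weight} is its degree minus $j$. It has \emph{order $0$} if all its one-particle operators belong to $\cO_0$. It has \emph{order $1$} if one of them is allowed to be in $\cO_1$. A \emph{polynomial} of given weight and order is a linear combination of such monomials, or of their integrals over compact continuous families.

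For null $Z,Z'$ we have
\begin{equation}\label{com}
\begin{gathered}
{}[X(A),X(A')]=(1|[A,A']1)+\sqrt\lambda X([A,A']),\\
[\dG(Z),X(A)]=X([Z,A]),\qquad[\dG(Z),\dG(Z')]=\dG([Z,Z']),
\end{gathered}
\end{equation}
and $[Z,Z']$ is null. The second line also holds for $Z=h$. Thus the commutator of polynomials of weights $d,d'$ has weight $d+d'-2$.

The \emph{symbol} $P^0$ of a polynomial $P$ is obtained by substituting $a_\xx=\lambda^{-1/2}+\xi_\xx$ and then setting $\lambda=0$. Explicitly, $X(A)^0=\xi^*(A1)+\xi(A^*1)$, while $\dG(Z)$ keeps its form. Taking symbols respects products and commutators.

On $\R^3$ we introduce the phonon operators $b_\pp^+=b_\pp^*$ and $b_\pp^-=b_{-\pp}$ by
\begin{equation}\label{bog}
\xi_\pp^*=\sum_{\sigma=\pm}\frac{1+\sigma y_\pp}{2\sqrt{y_\pp}}b_\pp^\sigma,\qquad
\xi_{-\pp}=\sum_{\sigma=\pm}\frac{1-\sigma y_\pp}{2\sqrt{y_\pp}}b_\pp^\sigma .
\end{equation}
Up to a constant the Bogoliubov Hamiltonian is $H_\bg=\int\omega(\pp)b_\pp^*b_\pp\dd\pp$. Let $\av\cdot_\bg$ be the quasi-free state with phonon occupation $\rho$. In this state $\xi$ has momentum distribution $n$, and $\xi+\xi^*$ has spectral density $S$.

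\begin{prop}\label{poly}
If $P$ has weight $2$ and order $1$, then $\av P\to\av{P^0}_\bg$. The same holds for $P=\dG(Z)$, if $Z$ is null and is the sum of an element of $\cO_{\rm s}$ and a second order differential operator with $C_c^\infty$ coefficients.
\end{prop}

\begin{proof}
The bounds below are uniform over compact families, so by dominated convergence it suffices to treat monomials. For null $Z$,
\[
z(\pp):=(\e^{\ii\pp\xx}|Z\e^{\ii\pp\xx})=(\e^{\ii\pp\xx}-1|Z(\e^{\ii\pp\xx}-1))
\]
satisfies $|z(\pp)|\le C\epsilon_\pp$. Since $\av{\dG(Z)}=\int z\epsilon^{-1}\dd\sK$, Proposition \ref{static}(1) settles this case.

Next let $P$ have $j\ge1$ and degree $d\le j+2$. We claim that $\av P\to0$. By \eqref{com} we can move the factor with an operator from $\cO_1$ to the right, at the cost of monomials of the same kind and of order $0$. Take $D$ containing all supports in its interior. For $A\in\cO_1$, the Schwarz and Poincar\'e inequalities give
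\[
\|\dG(QAQ)\Psi\|\le C\|(N_D^>T_D)^{1/2}\Psi\| .
\]
Each factor commutes with $N_D$ and changes $N_D^>$ by at most one. Hence \eqref{dec} and \eqref{Xb} imply, for $d\ge1$,
\[
|\av P|\le C\lambda^{j/2}\av{Y_D^dM_D^{d-1}}^{1/2}\av{M_D+T_D}^{1/2}.
\]
For $d\le2$ this is $O(\lambda^{j/2})$. For $d\ge3$ we have $\lambda^jM_D^{d-1}\le C\lambda M_D^2Y_D^{2d-6}$. The claim now follows from Proposition \ref{static}(3).

There remains $P=X(A)X(A')$. By the claim, we may change $A$ and $A'$ by null operators. For real $f,u\in C_c^\infty$ with $\int f=0$ and $\int u=1$ put
\begin{equation}\label{J}
J_f:=|f)(u|-|u)(f|,\qquad J_f1=f=-J_f^*1 .
\end{equation}
We choose $u$ with support disjoint from the functions $f$ that occur. The function $A1-\overline{A^*1}$ has mean zero. Consequently every $A$ is, modulo null operators, a linear combination of real functions and of operators $J_f$. This leaves three cases.

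For two functions use Proposition \ref{static}(2). For a function and a $J_f$, invariance under complex conjugation shows that in both states the expectation of the product is half that of the commutator. The latter converges by \eqref{com}.

For $X(J_f)X(J_{f'})$ put $C_f=\sqrt\lambda\,a^*(u)a(f)$. Then $X(J_f)=C_f^*-C_f$, and $X(f)$ can be replaced by $C_f^*+C_f$. In view of the first case and \eqref{com}, it suffices to treat
\[
C_f^*C_{f'}=a^*(f)a(f')\big(1+\sqrt\lambda X(|u)(u|)+\lambda\|u\|^2\big).
\]
The operator $|f)(f'|$ is null, so the first two paragraphs apply.
\end{proof}

\section{Quasiparticle spectrum from the density response}\label{s3}

\subsection{The Liouvillean}

On operators we use the positive form
\[
(F|G)_*:=L^{-3}\av{[F^*,[H,G]]}=L^{-3}\sum_{a,b}(P_a-P_b)(E_b-E_a)\overline{F_{ba}}G_{ba}.
\]
In this weighted $l^2$ space the Liouvillean $\cL=[H,\cdot]$ is multiplication by $E_b-E_a$, hence self-adjoint. We have $\|\phi_\kk\|_*^2=\bar n|\kk|^2$. The spectral measure of $\phi_\kk$ is even by reflection invariance. Its restriction to $]0,\infty[$ equals $\frac12\bar n|\kk|^2\mu$.

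For a polynomial $F$ let $F_\xx$ be its translate and $F_\kk:=\int_\Lambda\e^{\ii\kk\xx}F_\xx\dd\xx$. For example, $X(f)_\kk=\hat f(\kk)\phi_\kk$. Then
\begin{equation}\label{local}
(F_\kk|G_\kk)_*=\int\e^{\ii\kk\xx}\av{[F^*,\cL G_\xx]}\,\dd\xx,
\end{equation}
and the integrand vanishes outside a compact set independent of $\kappa$ and $L$.

By the Dixmier--Malliavin theorem \cite{DM}, every function in $C_c^\infty(\R^3)$ is a finite sum of convolutions of two such functions. Write $w=\sum_if_i*g_i$. Then $V=\int_\Lambda W_\xx\dd\xx$, where $W=\frac12\sum_iX(f_i)X(g_i(-\,\cdot))$ has weight $2$ and order $0$. From \eqref{com} we read off the following facts:
\begin{enumerate}
\item $\cL$ preserves the weight, and $(\cL F)^0=[H_\bg,F^0]$.
\item If $F$ has order $0$, then $\cL F$ has order $1$.
\item If $F$ is built from $\cO_{\rm s}$ only, then $\cL F$ has order $0$.
\end{enumerate}

\subsection{The two-phonon space}

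Let $\mathcal Q$ consist of the sums $F'+\dG(Z)$, where $F'$ has weight $2$ and order $0$, and $Z\in\cO_1$ is null. For $F\in\mathcal Q$ the symbol is quadratic, and
\[
\int\e^{\ii\kk\xx}F^0_\xx\dd\xx=\frac12\sum_{\sigma,\sigma'}\int\tilde F_{\sigma\sigma'}(\pp)\,b_\pp^\sigma b_\qq^{\sigma'}\dd\pp,\qquad\qq=\kk-\pp .
\]
The \emph{kernel} $\tilde F$ is chosen symmetric under $(\pp,\sigma)\leftrightarrow(\qq,\sigma')$. Let $\mathcal K$ be the Hilbert space of symmetric kernels with
\[
(\tilde F|\tilde G):=\frac12\sum_{\sigma,\sigma'}\int\dpp E_{\sigma\sigma'}\vartheta_{\sigma\sigma'}\overline{\tilde F_{\sigma\sigma'}}\,\tilde G_{\sigma\sigma'} .
\]
Note that $E_{\sigma\sigma'}\vartheta_{\sigma\sigma'}\ge0$. By Wick's theorem, this is the right side of \eqref{local} evaluated on symbols in the state $\av\cdot_\bg$. On kernels, $[H_\bg,\cdot]$ acts as the multiplication by $E_{\sigma\sigma'}$, which we denote by $\cL_\bg$.

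\begin{lemma}\label{gram}
For $F,G\in\mathcal Q$ we have $(F_{\kk_L}|G_{\kk_L})_*\to(\tilde F|\tilde G)$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{poly} under the integral \eqref{local}. Commutation with an element of $\cO_1$ preserves both $\cO_0$ and $\cO_1$. So if $G$ has order $0$, then $[F^*,\cL G_\xx]$ has weight $2$ and order $1$. By Hermitian symmetry, only the case $F=\dG(Z)$, $G=\dG(Z')$ is left. There $V$ contributes a polynomial of order $0$. The kinetic energy contributes $\dG([Z^*,[h,Z'_\xx]])$, whose argument is null and of second order.
\end{proof}

\begin{lemma}\label{core}
The kernels of $X(A)X(A')$, with $A,A'\in\cO_{\rm s}$, span a core of $\cL_\bg$.
\end{lemma}

\begin{proof}
Let $g_1,g_2\in C_c^\infty$ have mean zero, let $u$ be as in \eqref{J}, and put $A=|g_1)(u|+|u)(g_2|$. Then
\[
X(A)^0=\xi^*(g_1)+\xi(g_2)=\sum_\sigma\int\alpha_\sigma(\pp)b_\pp^\sigma\dd\pp .
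\]
The kernel of $X(A)X(A')$ is a constant times the symmetrization of $\alpha_\sigma(\pp)\alpha'_{\sigma'}(\qq)$.

The matrix in \eqref{bog} is smooth and invertible for $\pp\ne\0$, with entries $O(1+|\pp|^{-1/2})$. Hence any $\alpha_\pm\in C_c^\infty(\R^3\setminus\{\0\})$ come from Schwartz functions $g_1,g_2$ of mean zero. Approximate these in the Schwartz topology by $C_c^\infty$ functions of mean zero. The corresponding $\alpha_\pm$ converge uniformly with any polynomial weight. Since
\[
E_{\sigma\sigma'}\vartheta_{\sigma\sigma'}\le C(1+|\pp|^2)(1+|\pp|^{-1}+|\qq|^{-1}),
\]
the kernels converge in the graph norm. The graph closure of the span therefore contains all symmetric kernels in $C_c^\infty(\R^3\setminus\{\0,\kk\})$, and these form a core.
\end{proof}

\begin{prop}\label{spec}
For $F,G\in\mathcal Q$ and bounded continuous $\varphi$,
\[
(F_{\kk_L}|\varphi(\cL)G_{\kk_L})_*\to(\tilde F|\varphi(\cL_\bg)\tilde G).
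\]
\end{prop}

\begin{proof}
By polarization we may take $G=F$. Let $z\notin\R$ and $\varepsilon>0$. Lemma \ref{core} gives a polynomial $U$ of weight $2$, built from $\cO_{\rm s}$, with $\|(\cL_\bg-z)\tilde U-\tilde F\|<\varepsilon$. Since $(\cL-z)U-F\in\mathcal Q$, Lemma \ref{gram} shows that eventually
\[
\|(\cL-z)U_{\kk_L}-F_{\kk_L}\|_*<\varepsilon .
\]
Thus, up to $C\varepsilon/|\operatorname{Im}z|$, the number $(F_{\kk_L}|(\cL-z)^{-1}F_{\kk_L})_*$ equals $(F_{\kk_L}|U_{\kk_L})_*$. The latter converges to $(\tilde F|\tilde U)$, which is $(\tilde F|(\cL_\bg-z)^{-1}\tilde F)$ up to the same error. So the Stieltjes transforms of the spectral measures converge. Their masses converge by Lemma \ref{gram}, hence the measures converge weakly.
\end{proof}

\subsection{Equation of motion of the density}

Commuting $\phi_\kk$ twice with \eqref{TV} gives the exact identity
\begin{equation}\label{eom}
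\begin{gathered}
(\cL^2-\omega(\kk)^2)\phi_\kk=\sqrt\lambda R_\kk,\\
R_\kk:=\sum_{\pp+\qq=\kk}\Big(-(\kk\cdot\pp)(\kk\cdot\qq)a_\pp^*a_{-\qq}+L^{-3}\hat w(\pp)(\kk\cdot\pp)\phi_\pp\phi_\qq\Big).
\end{gathered}
\end{equation}

\begin{lemma}\label{force}
For real $f\in C_c^\infty$ there are $F,G\in\mathcal Q$ such that, for $\kk\ne\0$,
\[
\hat f(\kk)R_\kk=\cL F_\kk+G_\kk,\qquad\hat f(\kk)\,r=\cL_\bg\tilde F+\tilde G .
\]
\end{lemma}

\begin{proof}
Let $J=J_{hf}$ as in \eqref{J}. The operator $Z=[h,f]-J\in\cO_1$ is null. With $F=\dG(Z)$ we have $\cL X(f)=X(J)+\sqrt\lambda F$.

The operator $[h,J]-h^2f\in\cO_0$ is also null. Furthermore, $(1|[g,J]1)=2\int g\,hf$ for every function $g$. Hence \eqref{com} gives
\[
\cL X(J)=X(h^2f+2w*hf)+\sqrt\lambda G,
\]
with $G$ of weight $2$ and order $0$. Since $\omega^2=\epsilon^2+2\epsilon\hat w$, taking Fourier components proves the first identity.

It holds for all $\lambda$ and large $L$, so we may pass to symbols. In \eqref{eom} this replaces $a$ by $\xi$ in the first term, which contains no zero mode, and $L^{-3/2}\phi_\pp$ by $\xi_\pp^*+\xi_{-\pp}$. Inserting \eqref{bog} and symmetrizing gives the kernel $r_{\sigma\sigma'}$.
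\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $f$ with $\hat f(\kk)\ne0$. The functions $E^i/(1+E^2)$, $i=0,1,2$, are bounded. By Lemma \ref{force} and Proposition \ref{spec}, the spectral measure of $(1+\cL^2)^{-1/2}R_{\kk_L}$ converges weakly to that of $(1+\cL_\bg^2)^{-1/2}r\in\mathcal K$. The limit has no atom at $0$, because the weight $E_{\sigma\sigma'}\vartheta_{\sigma\sigma'}$ vanishes there. We may therefore multiply by
\[
1(E>0)\frac{1+E^2}{(E+\omega(\kk_L))^2}.
\]
Using \eqref{eom}, $\bar n\to1$ and $\lambda/\kappa=\hat v(\0)/\nu$, we find that $\tau_\kk$ is finite and
\[
\kappa^{-1}(E-\omega(\kk_L))^2\mu(\dd E)\to\tau_\kk\quad\text{weakly}.
\]
Now $\tilde\omega^2=\epsilon_{\kk_L}^2+\bar n\hat w(\kk_L)|\kk_L|^2$, so $\tilde\omega-\omega(\kk_L)=o(\sqrt\kappa)$ by Proposition \ref{static}(2). By the Schwarz inequality we can replace $\omega(\kk_L)$ by $\tilde\omega$. This proves the first assertion.

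For the second we use the sum rule of Puff \cite{Pu}, writing $\kk$ for $\kk_L$. We have $[(\cL N_\kk)^*,N_\pp]=(\kk\cdot\pp)N_{\pp-\kk}$. Evaluating $\|\cL N_\kk\|_*^2/\|N_\kk\|_*^2$ with this relation gives
\begin{align*}
\int E^2\mu(\dd E)={}&\epsilon_\kk^2+\frac3{\av N}\sum_\pp(\kk\cdot\pp)^2\av{a_\pp^*a_\pp}\\
&+\frac\lambda{L^3|\kk|^2\av N}\sum_\pp\hat w(\pp)(\kk\cdot\pp)^2\av{|N_{\kk-\pp}|^2-|N_\pp|^2}.
\end{align*}
Insert $\lambda|N_\pp|^2=|\phi_\pp|^2+\delta_{\pp,\0}(2L^3N-L^6/\lambda)$. The Kronecker term contributes
\[
\hat w(\kk)|\kk|^2\big(\bar n-(\bar n-1)^2/\bar n\big)=\bar n\hat w(\kk)|\kk|^2+o(\kappa).
\]
The other sums are $\lambda/\bar n$ times integrals against $\sK$ and $\sS$. Proposition \ref{static} then gives $\int(E^2-\tilde\omega^2)\mu(\dd E)=\kappa I_\kk+o(\kappa)$. Finally, use
\[
E^2-\tilde\omega^2=2\tilde\omega(E-\tilde\omega)+(E-\tilde\omega)^2.\qedhere
\]
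\end{proof}

\section{Evaluation of the decay rates}\label{s4}

\subsection{The vertex on the energy shell}

\begin{lemma}\label{shell}
If $E_{++}=\omega(\kk)$, then $\frac{\hat v(\0)}\nu r_{++}^2=2|\kk|^2\omega(\kk)j(\kk;\pp,\qq)^2$. If $E_{+-}=\omega(\kk)$, then $\frac{\hat v(\0)}\nu r_{+-}^2=2|\kk|^2\omega(\kk)j(\pp;\kk,\qq)^2$.
\end{lemma}

\begin{proof}
Put $a=\epsilon_\pp$, $b=\epsilon_\qq$, $e=\epsilon_\kk$ and $x=y_\pp$, $y=\pm y_\qq$, $z=y_\kk$. The shell condition is $ez=ax+by$. We have $\kk\cdot\pp=e+a-b$, $\kk\cdot\qq=e-a+b$ and $2\hat w(\pp)=a(x^2-1)$, with analogous formulas for $\hat w(\qq)$ and $\hat w(\kk)$. Expanding, one finds that both $2\sqrt{y_\pp y_\qq}\,r_{+\pm}$ and
\[
2e\big(\hat w(\kk)(1-xy)+\hat w(\pp)(1+zy)+\hat w(\qq)(1+zx)\big)
\]
are equal to
\[
e^2(xy-1)+e\big(a(x^2-1)+b(y^2-1)\big)+(a-b)(x-y)(ax+by).
\]
Compare with \eqref{j} and use $4e^2z=2|\kk|^2\omega(\kk)$.
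\end{proof}

\subsection{The Fermi Golden Rule}

In the variables $k=|\kk|$, $p=|\pp|$, $q=|\qq|$, the measure $\dd\pp$ becomes $2\pi k^{-1}pq\,\dd p\,\dd q$ on
\[
\Delta_k:=\{(p,q):|p-q|\le k\le p+q\}.
\]
Put $W_{\sigma\sigma'}:=pq\,\vartheta_{\sigma\sigma'}r_{\sigma\sigma'}^2$.

The function $\omega(p)=p\sqrt{p^2/4+\hat w(p)}$ extends to an odd real analytic function on $\R$. At $+\infty$ it differs from $p^2/2$ by a function which decreases rapidly together with its derivatives. So $\omega'$ has finitely many zeros. Let $\mathcal E$ be the finite set of $k>0$ such that $\omega(k)=\omega(p_1)\pm\omega(p_2)$ for some positive zeros $p_1,p_2$ of $\omega'$.

\begin{lemma}\label{holder}
If $k\notin\mathcal E$, then near $\omega(k)$ the measure $\tau_\kk$ has a H\"older continuous density $\tau'_\kk$, and
\begin{equation}\label{dens}
\pi\tau_\kk'(\omega(k))=\gamma_\BB+\gamma_\LL=\frac{\hat v(\0)}{16\pi\nu k^3\omega(k)}\sum_{\sigma,\sigma'}\int_{\Delta_k}W_{\sigma\sigma'}\,\delta\big(E_{\sigma\sigma'}-\omega(k)\big)\,\dd p\,\dd q .
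\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma,\sigma'$ and drop them from the notation. The function $W$ is smooth on $\Delta_k$ away from the corners $(k,0)$ and $(0,k)$. Near $(k,0)$ it is $q$ times a polynomial, with smooth coefficients, in
\[
\frac{\kk\cdot\qq}q=\frac{k^2+q^2-p^2}{2q}.
\]
This quotient is bounded on $\Delta_k$ and has gradient $O(1/q)$ near the corner. The other corner is symmetric. Hence $W$ is locally Lipschitz.

Consider the part of $\Delta_k$ where $E$ is close to $\omega(k)$. There $|\nabla E|\ge c$, because $k\notin\mathcal E$. This part is bounded if $\sigma=\sigma'$. If $\sigma\ne\sigma'$, then $W$ and $\nabla W$ decrease rapidly, thanks to $\vartheta$.

By the coarea formula, the image of $W\dd p\,\dd q$ under $E$ has as its density at $e$ the flux $\Phi(e)$ of $W\nabla E/|\nabla E|^2$ through $\{E=e\}$. The divergence theorem on $\{e_1<E<e_2\}$ gives
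\[
|\Phi(e_2)-\Phi(e_1)|\le C(e_2-e_1)+C\operatorname{length}\big(\partial\Delta_k\cap\{e_1\le E\le e_2\}\big).
\]
On each of the three lines bounding $\Delta_k$, the function $E$ is analytic and $|E|\to\infty$ at infinity. So its level sets there are finite and its critical points have finite order. The length is therefore $O((e_2-e_1)^\alpha)$ for some $\alpha>0$.

Now \eqref{tau} shows that $\tau_\kk'$ is H\"older continuous and that $\pi\tau_\kk'(\omega(k))$ is the right side of \eqref{dens}. By Lemma \ref{shell}, the term $(+,+)$ is $\gamma_\BB$, and each of the terms $(+,-)$ and $(-,+)$ is $\gamma_\LL/2$. The term $(-,-)$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Integrate the identity
\[
\frac1{z-E}=\frac1{z-\tilde\omega}+\frac1{(z-\tilde\omega)^2}\Big(E-\tilde\omega+\frac{(E-\tilde\omega)^2}{z-E}\Big)
\]
against $\mu$, and expand $\e^{-\ii t(E-\tilde\omega)}$ in the same way. With $x=E-\omega(\kk)$, Theorem \ref{T1} gives
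\begin{align*}
\lim\frac{\Sigma(\tilde\omega+\ii\varepsilon)}\kappa&=m_\kk-\int\frac{\dd\tau_\kk}{x-\ii\varepsilon},\\
\lim\frac{\ii(A(t)-1)}{\kappa t}&=m_\kk-\int\frac{tx-\sin tx}{tx^2}\dd\tau_\kk-\ii\int\frac{1-\cos tx}{tx^2}\dd\tau_\kk .
\end{align*}
In the second line, the first integrand is odd, is bounded by $2/|x|$ and tends to $1/x$. The second is $\pi$ times the Fej\'er kernel. By Lemma \ref{holder}, as $\varepsilon\searrow0$ and $t\to+\infty$, both lines tend to
\[
m_\kk-\mathrm{PV}\!\int\frac{\dd\tau_\kk}x-\ii(\gamma_\BB+\gamma_\LL).
\]
The last assertion follows because $A(t)-1=O(\kappa)$ for fixed $t$.
\end{proof}

\subsection{Low momenta at arbitrary temperature}

\begin{proof}[Proof of Theorem \ref{T3}]
Small $k$ do not belong to $\mathcal E$, so we can use \eqref{dens}. On the shell $(+,+)$ we have $p,q\le k$ and $\omega'\ge\sqrt\nu/2$. There $r^2\le Cpqk^4$ and $\vartheta\le C(p^{-1}+q^{-1})$. Thus $\gamma_\BB=O(k^4)$.

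On the shell $(+,-)$ we have $\omega(p)-\omega(q)=\omega(k)$ and $|p-q|\le k$. Hence $|\omega'|\ge\omega(k)/k$ somewhere between $p$ and $q$. Since $\omega''$ is bounded, $|\omega'|\ge\sqrt\nu/2$ on $[q-k,q+k]$ for small $k$, uniformly in $q$. So each $q$ has at most one partner $p$, and
\[
\frac{\gamma_\LL}k=\frac{\hat v(\0)}{8\pi\nu}\int\frac{pq\,\vartheta_{+-}}{\omega(k)}\Big(\frac{r_{+-}}{k^2}\Big)^2\frac{\dd q}{|\omega'(p)|},
\]
where we integrate over the $q$ which have a partner.

As $k\to0$, a fixed $q>0$ eventually has a partner if $|\omega'(q)|>\sqrt\nu$, and has none if $|\omega'(q)|<\sqrt\nu$. Equality holds at finitely many points. In the first case $(p-q)/k\to\sqrt\nu/\omega'(q)$ and $\kk\cdot\pp/k\to q\sqrt\nu/\omega'(q)$. Use $\kk\cdot\qq=k^2-\kk\cdot\pp$ and $2\omega\omega'=q(q^2+2\hat w+q\hat w')$. With all functions on the right evaluated at $q$, we get
\[
\frac{r_{+-}}{k^2}\to\frac1{y}\Big(\frac\nu{\omega'^2}(q^2+2\hat w+q\hat w')+\hat w\Big)=\frac{\nu q}{\omega'}+\frac{q^2\hat w}{2\omega}.
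\]
Moreover,
\[
\frac{pq\,\vartheta_{+-}}{\omega(k)}=\frac{pq\sinh\frac{\beta\omega(k)}2}{2\omega(k)\sinh\frac{\beta\omega(p)}2\sinh\frac{\beta\omega(q)}2}\to\frac{\beta q^2}{4\sinh^2\frac{\beta\omega(q)}2}.
\]
Uniformly in small $k$, the first quantity is bounded in absolute value by $C(1+q)^2$, and the second by $C\e^{-cq}$. Dominated convergence completes the proof.
\end{proof}

\end{document}
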